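# Sharp logarithmic half-space theorems for the elliptic and parabolic Allen–Cahn equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u$ be a nonconstant bounded solution of $\Delta u=u^3-u$ in $\mathbb R^n$. We prove that $u$ is one-dimensional if $x_n+\frac1{\sqrt2}\log|x|\to+\infty$ along its zero set. The constant is optimal for every $n\ge4$. More generally, a one-sided bound $x_n\ge-\Lambda\log(2+|x|)-\Lambda'$ on the zero set forces a two-sided logarithmic bound and energy growth of order $R^{n-1}$. The density at infinity is then an integer $Q\le1+\sqrt2\,\Lambda$. No stability, monotonicity or energy bound is assumed. We prove these results for ancient solutions of the parabolic equation, with general double-well potentials. In the parabolic class the bound is attained for every $Q$ and in every dimension.

## 1. Introduction

### Previous results

When does an entire solution of a phase transition equation depend on only one variable? Farina, Novaga and Pinamonti [FNP] gave an answer in every dimension, for equations with drift, assuming a stability condition and an energy bound. For the Allen–Cahn equation
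$$\Delta u=u^3-u\quad\text{in }\mathbb R^n,\tag{1.1}$$
stability or monotonicity alone can suffice only in low dimensions [DKW]. See [CFFFS, LLWWWW] and the preprint [O] for the recent progress there.

A second line of work holds in every dimension and assumes only something about the position of the interface.

* **Slabs.** A nonconstant solution whose zero set lies in a slab is one-dimensional. This is Gibbons' conjecture [BBG, BHM, F1], in the form given by Farina [F2]. Berestycki and Hamel [BH] proved the parabolic analogue.
* **Half-spaces.** Hamel, Liu, Sicbaldi, Wang and Wei [HLSWW] replaced the slab by a half-space for $n\le3$, and asked about higher dimensions. Lee [L] recently proved the half-space theorem for (1.1) in every dimension.
* **Beyond half-spaces.** The results I know at the logarithmic scale concern solutions in $\mathbb R^3$ that are assumed to have exactly two ends, asymptotic to $x_3=k_i\log|x'|+c_i$. Following Gui, Liu and Wei [GLW], Liang and Yang [LY] excluded the cases $-\frac1{\sqrt2}<k_2<k_1<\frac1{\sqrt2}$ and $k_1=-k_2=\frac1{\sqrt2}$.

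Non-planar solutions with logarithmic ends exist for all $n\ge3$ [ADW, GLW]. This paper shows how far the interface of an arbitrary non-planar solution must descend, and that this depth controls the energy.

### Setting and main theorem

Let $n\ge2$. Let $W$ be smooth, with
$$W>0\text{ on }(-1,1),\qquad W(\pm1)=W'(\pm1)=0,\qquad W''(\pm1)=\mu^2,\quad\mu>0 .$$
Fix $b\in(0,1)$ such that $W''(s)>0$ for $b\le|s|\le1$. Let $H$ be the heteroclinic, defined by $H'=\sqrt{2W(H)}$ and $H(0)=0$. Put $\sigma=\int_{-1}^1\sqrt{2W}$. For (1.1) we have $W=\frac14(1-u^2)^2$, $\mu=\sqrt2$ and $H(s)=\tanh(s/\sqrt2)$.

An *ancient solution* is a smooth function $u:\mathbb R^n\times(-\infty,0]\to(-1,1)$ with
$$u_t=\Delta u-W'(u).\tag{1.2}$$
For $X=(x,t)$ write $\|X\|=|x|+\sqrt{|t|}$. The *interface* and the *energy density* are
$$Z=\{X:\ t\le0,\ |u(X)|\le b\},\qquad E=\tfrac12|\nabla u|^2+W(u).$$
The *density at infinity* is
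$$Q=\frac1\sigma\lim_{T\to\infty}(4\pi T)^{-\frac{n-1}2}\int_{\mathbb R^n}E(x,-T)\,e^{-|x|^2/4T}\,dx\in(0,\infty].$$
The limit exists by Lemma 6 below, and $H(x_n)$ has $Q=1$.

**Theorem 1.** *Let $u$ be an ancient solution. Suppose that for some $\Lambda,\Lambda'\ge0$,*
$$x_n\ge-\Lambda\log(2+\|X\|)-\Lambda'\quad\text{on }Z.\tag{1.3}$$
*Then the following hold.*

**(a)** *$Q$ is finite and is an integer. Moreover $\int_{B_R(x)}E(\cdot,t)\le C_n\sigma QR^{n-1}$ for all $x,t,R$.*

**(b)** *There is $C$ such that $|x_n|\le C\log(2+\|X\|)$ on $Z$.*

**(c)** *We have*
$$\liminf_{X\in Z,\ \|X\|\to\infty}\Big(x_n+\frac{Q-1}{\mu}\log\|X\|\Big)<+\infty .$$
*In particular $Q\le1+\mu\Lambda$.*

**(d)** *If $Q=1$, then $u=H(\pm x_n+a)$ for some $a\in\mathbb R$.*

**Corollary 2.** *Let $u$ be an ancient solution with $x_n+\mu^{-1}\log\|X\|\to+\infty$ as $\|X\|\to\infty$ in $Z$. Then $u=H(\pm x_n+a)$.*

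For (1.1) it is enough to locate the zero set.

**Corollary 3.** *Let $u$ be a nonconstant bounded solution of (1.1).*

1. *If $x_n+\frac1{\sqrt2}\log|x|\to+\infty$ as $|x|\to\infty$ in $\{u=0\}$, then $u=\pm\tanh((x_n-a)/\sqrt2)$.*
2. *If $x_n\ge-\Lambda\log(2+|x|)-\Lambda'$ on $\{u=0\}$, then $|x_n|\le C\log(2+|x|)$ on $\{u=0\}$. Moreover*
$$\lim_{R\to\infty}\frac1{\sigma\omega_{n-1}R^{n-1}}\int_{B_R}E$$
*is an integer not exceeding $1+\sqrt2\,\Lambda$. Here $\omega_{n-1}$ is the volume of the unit ball of $\mathbb R^{n-1}$.*
3. *If $n=3$ and the hypothesis of part 2 holds with $\Lambda=1/\sqrt2$, then $u$ is one-dimensional.*

The next corollary concerns the semilinear equation of [FNP] with weight $e^{\beta\cdot x}$.

**Corollary 4.** *Let $v:\mathbb R^n\to(-1,1)$ solve $\Delta v+\beta\cdot\nabla v=W'(v)$, where $\beta$ is a constant vector orthogonal to $e_n$. If $x_n+\frac1{2\mu}\log|x|\to+\infty$ as $|x|\to\infty$ in $\{|v|\le b\}$, then $v=H(\pm x_n+a)$.*

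Corollary 3 contains the theorem of [L] and the two-end nonexistence results above. To my knowledge, parts (a)–(c) and the three corollaries are new. Rigidity at density one, which is part (d), is known for stationary and eternal solutions [W, NW]. We include a direct proof, so that the proof of Theorem 1 uses only standard parabolic theory and the Gaussian Poincaré inequality.

### Sharpness

Take the quartic potential.

* For every $k$, del Pino and Gkikas [DG] constructed an ancient solution $u(x_n,t)$ with $k$ layers, located at
$$x_n=\tfrac1{\sqrt2}\big(j-\tfrac{k+1}2\big)\log|t|+O(1),\qquad j=1,\dots,k .$$
It has $Q=k$ and satisfies (1.3) with $\Lambda=(k-1)/\sqrt2$. So (c) is optimal for every $Q$ and $n$. The case $k=2$ shows that in Corollary 2, "tends to $+\infty$" cannot be weakened to "is bounded below".
* For $n\ge4$, Agudelo, del Pino and Wei [ADW] constructed solutions of (1.1) with two ends $x_n=\pm(\frac1{\sqrt2}+o(1))\log|x'|$. So the constant in Corollary 3(1) is optimal for all $n\ge4$.
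* For $\beta\ne0$, the two-dimensional travelling waves of [CGHNR] have interfaces $|x_n|=\frac1{2\mu}\log|x|+O(1)$. So Corollary 4 is optimal.

I do not claim that Corollary 3 is optimal for $n\le3$. For $n=3$, the examples of [GLW] place the optimal constant in $[1/\sqrt2,\sqrt2]$, and I do not determine it.

### Method

Modica's inequality [M] says that the stress tensor is positive semidefinite. Its vertical component was already used in [HLSWW]. We observe that this positivity lets us insert any nonnegative convex function of $x_n$ into Ilmanen's monotonicity formula [I], as Ecker and Huisken did for mean curvature flow [EH].

The resulting formula has two uses. Its dissipation keeps the layers about $\frac2\mu\log R$ apart at scale $R$. Its monotonicity prevents layers seen at a small scale from escaping upwards at a larger one. So they must spread downwards, and (1.3) limits how many there can be.

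Counting layers on vertical lines follows [HT]. Obtaining height estimates from weighted monotonicity is in the spirit of [DGS].

## 2. The weighted monotonicity formula

Write $x=(y,z)\in\mathbb R^m\times\mathbb R$, where $m=n-1$. We extend $u$ to all $t\in\mathbb R$ by solving the Cauchy problem. The set $Z$ still refers only to $t\le0$. All derivatives of $u$ are bounded, so any sequence of translates has a subsequence converging smoothly on compact sets. Constants $c,C>0$ may depend on $n$, $W$, $b$, $u$ and the constants in (1.3). We will use
$$W(s)\asymp(1-|s|)^2\ \text{ on }[-1,1],\qquad W(H(s))\asymp e^{-2\mu|s|}\ \text{ on }\mathbb R .$$
Define
$$\xi=W(u)-\tfrac12|\nabla u|^2,\qquad P=E-u_z^2=\xi+|\nabla_yu|^2 .$$

**Lemma 5.**

1. *$\xi\ge0$.*
2. *$|D^2u|\le C\sqrt{W(u)}$.*
3. *If $t\le0$ and $B_r(x)\times(t-r,t]$ does not meet $Z$, then $E(x,t)\le Ce^{-cr}$.*

*Proof.* (1) This is Modica's inequality; see [BG] for the parabolic case. We recall the argument. The function $p=-\xi$ satisfies
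$$p_t-\Delta p=W'(u)^2-|D^2u|^2,\qquad\nabla p=D^2u\,\nabla u-W'(u)\nabla u .$$
Where $\nabla u\neq0$, it follows that
$$p_t-\Delta p\le-2W'(u)\,\frac{\nabla u\cdot\nabla p}{|\nabla u|^2}.$$
Suppose $\kappa=\sup p>0$. Passing to a limit of translates, we may assume $p(0,0)=\kappa$. Since $\nabla u\ne0$ where $p>0$, the strong maximum principle shows that $\{x:p(x,0)=\kappa\}$ is open. It is also closed. Hence $|\nabla u(\cdot,0)|^2\ge2\kappa$ everywhere, which is impossible for a bounded function.

(2) Let $w=1-u$ or $w=1+u$. Then $w_t=\Delta w+qw$, where $q$ is bounded with bounded derivatives. By (1), $|\nabla w|\le Cw$. Comparison with the heat equation gives, for $0\le s\le1$,
$$w(x,t)\ge e^{-Cs}\big(e^{s\Delta}w(\cdot,t-s)\big)(x)\ge c\,w(x,t-s).$$
Thus $w\le Cw(x,t)$ on $B_1(x)\times[t-1,t]$. Schauder estimates give $|D^2u(x,t)|\le Cw(x,t)$. The two choices of $w$ give the claim.

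(3) Translate $(x,t)$ to the origin. In the cylinder, $w=1-|u|$ satisfies $w_t\le\Delta w-\lambda^2w$, where $\lambda^2=\min_{b\le|s|\le1}W''(s)$. The function
$$e^{-\lambda^2(t+r)}+2e^{-\lambda r/\sqrt n}\sum_i\cosh(\lambda x_i)$$
solves the corresponding equation and is at least $1$ on the parabolic boundary. So $w(0,0)\le Ce^{-cr}$. Finally, $E\le2W(u)\le Cw^2$ by (1). ∎

For a center $X_0=(x_0,t_0)$ and $t<t_0$, put $\tau=t_0-t$ and
$$\rho_{X_0}=(4\pi\tau)^{-m/2}e^{-|x-x_0|^2/4\tau},\qquad
\mathcal D=\Big(u_t-\frac{(x-x_0)\cdot\nabla u}{2\tau}\Big)^2+\frac{\xi}{2\tau}\ \ge0 .$$
For a function $\chi(z)$ of polynomial growth and $T>-t_0$, set
$$\Phi_\chi(X_0,T)=\int_{\mathbb R^n}\chi(z)\,E(x,-T)\,\rho_{X_0}(x,-T)\,dx .$$
We write $\Phi_\chi(T)$ and $\rho$ when $X_0=0$.

**Lemma 6.** *Let $\chi\in C^2(\mathbb R)$, with $\chi,\chi',\chi''$ of polynomial growth. Then*
$$\partial_T\Phi_\chi(X_0,T)=\int_{\{t=-T\}}\big(\chi''P+\chi\mathcal D\big)\rho_{X_0}\,dx.\tag{2.1}$$
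*In particular, $\Phi_\chi(X_0,\cdot)$ is nondecreasing for every nonnegative convex $\chi$ of polynomial growth.*

*Proof.* We may take $X_0=0$. Let $\mathsf S=E\,\mathrm{Id}-\nabla u\otimes\nabla u$, so that $\mathsf S_{nn}=P$. Equation (1.2) gives
$$E_t=\operatorname{div}(u_t\nabla u)-u_t^2,\qquad\operatorname{div}\mathsf S=-u_t\nabla u.\tag{2.2}$$
By the first identity,
$$\frac d{dt}\int\chi E\rho=\int\chi E\rho_t-u_t\nabla u\cdot(\chi\nabla\rho+\rho\nabla\chi)-\chi\rho u_t^2 .$$
Test the second identity with the vector field $\chi\nabla\rho-\rho\nabla\chi$. The mixed terms cancel because $\mathsf S$ is symmetric, so
$$0=\int\chi\,\mathsf S:D^2\rho-\rho\chi''P-u_t\nabla u\cdot(\chi\nabla\rho-\rho\nabla\chi).$$
Since $\operatorname{tr}\mathsf S=mE+\xi$, direct differentiation of $\rho$ gives
$$E\rho_t+\mathsf S:D^2\rho=-\rho\Big(\frac{(x\cdot\nabla u)^2}{4\tau^2}+\frac\xi{2\tau}\Big).$$
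Add the two integral identities and use $\nabla\rho=-x\rho/2\tau$. This gives (2.1), since $T=-t$. The last assertion follows by mollifying $\chi$, since $P,\mathcal D\ge0$. ∎

We record four consequences.

**Change of center.** Let $T$ be large and $\|X_0\|\le T^{1/8}$. At time $-T$ we have $\rho_{X_0}/\rho=1+O(T^{-1/8})$ on $\{|x|\le T^{3/4}\}$. The rest of space contributes $O(e^{-c\sqrt T})$ to the integrals. Hence, for $\chi\in\{1,z,|z|\}$,
$$|\Phi_\chi(X_0,T)-\Phi_\chi(T)|\le CT^{-1/8}\big(1+\Phi_{|\chi|}(T)\big).\tag{2.3}$$

**Energy bound.** By (2.3), $\Phi_1(X_0,T)$ increases to $\sigma Q$ for every $X_0$. Using the center $(x,t+R^2)$ for the second inequality, we get
$$\Phi_1(X_0,T)\le\sigma Q,\qquad\int_{B_R(x)}E(\cdot,t)\le C_n\sigma QR^m.\tag{2.4}$$

**Height bound.** Let $X_0=(y_0,z_0,t_0)\in Z$. For a small fixed $r\in(0,1)$ we have $E\ge c$ on $B_r(x_0)\times\{t_0-r\}$. Monotonicity with $\chi=|z|$ gives
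$$|z_0|\le1+C\,\Phi_{|z|}(X_0,T)\qquad\text{for }T\ge1-t_0.\tag{2.5}$$

**Motion of the mean height.** Apply (2.1) with $\chi=1,z,z^2$, and use Cauchy–Schwarz for the measure $\mathcal D\rho\,dx\,dt$. For $0<T_1<T_2$,
$$|\Phi_z(T_2)-\Phi_z(T_1)|^2\le\big(\Phi_1(T_2)-\Phi_1(T_1)\big)\,\Phi_{z^2}(T_2).\tag{2.6}$$

Finally, let $G_T(y)=(4\pi T)^{-m/2}e^{-|y|^2/4T}$. This is a probability density on $\mathbb R^m$, and $\rho(x,-T)=G_T(y)e^{-z^2/4T}$. At time $-T$, "probability" refers to $G_T\,dy$, and we write $\langle f\rangle=\int fG_T\,dy$. We will use the Gaussian $L^1$ Poincaré inequality
$$\big\langle|f-\langle f\rangle|\big\rangle\le C\sqrt T\,\langle|\nabla f|\rangle.\tag{2.7}$$

## 3. Vertical lines

Fix $(y,t)$ and put $v(z)=u(y,z,t)$. In this section integrals are taken in $z$, and constants do not depend on $(y,t)$. For an interval $I$, let $I^+$ be its $1$-neighbourhood.

**Lemma 7.**

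1. *If $z_1<z_2$ are zeros of $v$, then for every $s\in\mathbb R$,*
$$\int_{z_1-1}^{z_2+1}e^{-\mu|z-s|}P\ \ge\ c\exp\Big(-\mu(z_2-z_1)-\mu\Big|\frac{z_1+z_2}2-s\Big|\Big).$$

2. *Let $I$ be a compact interval with $|I|\ge1$. Suppose $\int_{I^+}P\le\varepsilon$, with $\varepsilon$ small. Then the zeros $z_1<\dots<z_N$ of $v$ in $I$ are simple and at least $\mu^{-1}\log(1/\varepsilon)-C$ apart, and*
$$\int_IE\le(N+2)\sigma+C|I|\varepsilon .$$

3. *Suppose in addition that $W(v)\le\varepsilon$ at both endpoints of $I$. Then, for every $1$-Lipschitz $\chi$,*
$$\Big|\int_IE-N\sigma\Big|\le C|I|\varepsilon,\qquad
\Big|\int_I\chi E-\sigma\sum_j\chi(z_j)\Big|\le CN+C|I|\varepsilon\sup_I|\chi| .$$

*Proof.* We first show that, for some $C_1\ge1$,
$$v'(z_*)^2\le W(v(z_*))\quad\Longrightarrow\quad W(v(z_*))\le C_1\int_{z_*-1}^{z_*+1}P.\tag{3.1}$$
Put $w_*=W(v(z_*))$. Lemma 5 gives $|(W\circ v)'|\le CW(v)$ and $|v''|\le C\sqrt{W(v)}$. So for $|z-z_*|\le r\le1$,
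$$W(v)=(1+O(r))w_*,\qquad|v'|\le(1+Cr)\sqrt{w_*}.$$
For a small fixed $r$, this gives $P\ge W(v)-\frac12v'^2\ge w_*/4$ on that interval. This proves (3.1).

(1) Let $\bar z=(z_1+z_2)/2$, and choose $z_*\in(z_1,z_2)$ with $v'(z_*)=0$. The function $\zeta=H^{-1}(v)$ is $1$-Lipschitz by Lemma 5(1), and it vanishes at $z_1$ and $z_2$. Thus $|\zeta(z_*)|\le\frac12(z_2-z_1)-|z_*-\bar z|$, and
$$W(v(z_*))\ge c\exp\big(-\mu(z_2-z_1)+2\mu|z_*-\bar z|\big).$$
Now apply (3.1) and $|z_*-s|\le|z_*-\bar z|+|\bar z-s|$.

(2) and (3). The separation follows from (1) with $s=\bar z$. In particular $N\le2|I|$.

Let $U=\{z\in I:W(v(z))>C_1\varepsilon\}$. It contains all the zeros in $I$. On $I\setminus U$ we have $E\le2C_1\varepsilon$. On $U$, (3.1) gives $v'^2>W(v)$, that is, $|\zeta'|>1/\sqrt2$. So $v$ is strictly monotone on each component of $U$, and its zeros are simple.

Since $|v'|\le\sqrt{2W(v)}$, we also have
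$$0\le E-\sqrt{2W(v)}\,|v'|=\tfrac12|\nabla_yu|^2+\tfrac12\big(\sqrt{2W(v)}-|v'|\big)^2\le P .$$
Hence each component of $U$ carries energy at most $\sigma+\varepsilon$.

Consider a component that contains no endpoint of $I$. It is mapped by $v$ onto the whole interval $\{s\in(-1,1):W(s)>C_1\varepsilon\}$. It therefore contains exactly one zero $z_j$ and carries energy $\sigma+O(\varepsilon)$. On this component $|\zeta|\ge|z-z_j|/\sqrt2$, so $E\le Ce^{-c|z-z_j|}$.

At most two components contain an endpoint of $I$, and none does in case (3). Summing over the components gives all the assertions. ∎

## 4. The density is finite

From now on we assume (1.3). Apply Lemma 5(3) with $r=|z|/2$. All points $X'$ of that cylinder satisfy $\|X'\|\le2\|X\|+1$. So there is $A\ge1$ such that
$$E(X)\le Ce^{-c|z|}\qquad\text{if }t\le0\text{ and }z\le-A\log(2+\|X\|).\tag{4.1}$$

Let $T$ be large, $L=\log T$ and $I=[-2AL,L]$. Take $\chi=(2L-z)_+^3$. Since $E$ is bounded, (4.1) gives $\Phi_\chi(2T)\le CL^4$; the region $|x|>T$ is negligible by Gaussian decay. Also $\chi''\ge1$ on $I^+$. By (2.1), there is $T'\in[T,2T]$ such that, at time $-T'$,
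$$\Big\langle\int_{I^+}P\,dz\Big\rangle\le\frac{CL^4}T .$$

The vertical lines with $\int_{I^+}P>T^{-1/2}$ have probability at most $CL^4T^{-1/2}$. On these lines we use the trivial bound $\int_IE\le CL$.

On every other line, Lemma 7(2) shows that the zeros in $I$ are at least $L/(2\mu)-C$ apart. There are thus at most $C$ of them, and $\int_IE\le C$.

Together with (4.1), these bounds give
$$\Phi_{(L-z)_+}(T')\le CL .$$
Fix $T_0>0$. By monotonicity, $\Phi_{(1-z/L)_+}(T_0)\le C$ for all large $T$. Letting $T\to\infty$ gives $\Phi_1(T_0)\le C$, with $C$ independent of $T_0$. Hence $Q<\infty$.

The energy bound in (a) is now (2.4). Moreover, with $z_-=\max(-z,0)$, (4.1) and (2.4) give
$$\Phi_{z_-}(T)\le C\log T\qquad(T\ge2).\tag{4.2}$$

## 5. The two-sided bound

For $R\ge1$ let
$$h(R)=1+\sup\{|z|:X\in Z,\ \|X\|\le R\}\le1+R,$$
with $\sup\emptyset=0$.

Let $x\in B_R$, $-R^2\le t\le0$ and $|z|\ge2h(4R)$. Then Lemma 5(3) applies with $r=|z|/2$, so $E\le Ce^{-c|z|}$. Using (2.4) on the rest of $B_R$, we obtain
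$$\int_{B_R}z^pE(x,t)\,dx\le CR^mh(4R)^p\qquad(p=2,4,\ \ -R^2\le t\le0).\tag{5.1}$$

Call $R$ *regular* if $h(2^jR)\le4^jh(R)$ for all integers $j\ge0$. Let $R$ be large and regular, and put $T=2R^2$. Summing (5.1) over dyadic annuli gives
$$\Phi_{z^2}(T)\le Ch(R)^2,\qquad\Phi_{z^4}(T)\le Ch(R)^4.\tag{5.2}$$

If $X_0\in Z$ and $\|X_0\|\le R$, then at time $-T$,
$$\rho_{X_0}^2/\rho\le CR^{-m}e^{-|x|^2/8T}.$$
By Cauchy–Schwarz and (2.4), $\Phi_{|z|}(X_0,T)^2\le C\Phi_{z^2}(T)$. Then (2.5), Hölder's inequality and (5.2) give
$$h(R)^2\le C+C\Phi_{z^2}(T)\le C+C\,\Phi_{|z|}(T)^{2/3}h(R)^{4/3}.$$
Thus $h(R)\le C+C\Phi_{|z|}(T)$.

Now $\Phi_{|z|}=\Phi_z+2\Phi_{z_-}$. By (2.6), (4.2) and (5.2), for any $T_0\in(0,T)$,
$$h(R)\le C\log R+C|\Phi_z(T_0)|+C\big(\sigma Q-\Phi_1(T_0)\big)^{1/2}h(R).$$
The constants do not depend on $T_0$ or $R$. Fix $T_0$ so large that the last coefficient is at most $1/2$. Then $h(R)\le C\log R$ for every large regular $R$.

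For an arbitrary large $R$, choose an integer $i\ge0$ that maximizes $4^{-i}h(2^iR)$. It exists because $h$ grows at most linearly. Then $2^iR$ is regular, and
$$h(R)\le4^{-i}h(2^iR)\le C4^{-i}\log(2^iR)\le C\log R .$$
This proves (b).

As in (4.1), after enlarging $A$ we have
$$E(X)\le Ce^{-c|z|}\qquad\text{if }t\le0\text{ and }|z|\ge A\log(2+\|X\|).\tag{5.3}$$
Consequently
$$\Phi_{|z|}(T)\le C\log T,\qquad\Phi_{z^2}(T)\le C(\log T)^2\qquad(T\ge2).\tag{5.4}$$

## 6. Counting the layers

In Sections 6–8, $T$ is large, $L=\log T$ and $I=[-L^2,L^2]$. We write $f\lesssim g$ if $f\le CL^Cg$ for some constant $C$.

For $\chi\in\{1,z,|z|\}$ put
$$M_\chi(y)=\int_I\chi(z)E(y,z,-T)\,dz .$$
By (5.3), and since $e^{-z^2/4T}=1+O(L^4/T)$ on $I$,
$$|M_\chi|\lesssim1,\qquad|\Phi_\chi(T)-\langle M_\chi\rangle|\lesssim T^{-1}.\tag{6.1}$$

Call $T$ *good* if
$$\int_{\{t=-T\}}(P+\mathcal D)\rho\,dx\le\frac{L^3}T .$$
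By (2.1) with $\chi=1$ and $\chi=z^2$, and by (5.4), the integral of the left side over $[T,2T]$ is at most $CL^2$. So the times in $[T,2T]$ that are not good have logarithmic measure at most $C/L$.

**Proposition 8.** *$Q$ is a positive integer, and $\Phi_z(T)$ stays bounded as $T\to\infty$.*

*For each large good $T$ there is a set $\mathcal G\subset\mathbb R^m$ whose complement has probability $\lesssim T^{-1/4}$, with the following property. For $y\in\mathcal G$, the function $u(y,\cdot,-T)$ has exactly $Q$ zeros $z_1<\dots<z_Q$ in $I$, all simple, and*
$$M_\chi(y)=\sigma\sum_{j=1}^Q\chi(z_j)+O(1)\qquad(\chi=z,\ |z|).\tag{6.2}$$
*Moreover,*
$$\langle|M_1-\sigma Q|\rangle\lesssim T^{-1/4},\qquad\langle|\nabla M_1|+|\nabla M_z|\rangle\lesssim T^{-1/2}.\tag{6.3}$$

*Proof.* Let $T$ be good. At time $-T$, write $\|f\|_2^2=\langle\int_If^2dz\rangle$. We have
$$|\nabla_yu|^2\le P,\qquad u_t^2\le2\mathcal D+|x|^2E/T^2 .$$
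Also $\int|x|^2E\rho\le CT$ by (2.4). Hence
$$\|\nabla_yu\|_2+\|u_t\|_2\lesssim T^{-1/2}.$$
For horizontal indices $i,k\le m$, integrate by parts in $y_k$ and use the boundedness of the derivatives of $u$:
$$\|u_{ik}\|_2^2=-\Big\langle\int_Iu_i\Big(u_{ikk}-\frac{y_k}{2T}u_{ik}\Big)dz\Big\rangle\lesssim T^{-1/2}.$$

For $\chi=1$ or $\chi=z$, the second identity in (2.2) gives
$$\partial_iM_\chi=\int_I\Big[\chi\Big(\sum_{k\le m}\partial_k(u_iu_k)-u_tu_i\Big)-\chi'u_iu_z\Big]dz+\big[\chi u_iu_z\big]_{z=-L^2}^{z=L^2}.$$
By (5.3), the average size of the boundary term is smaller than any power of $1/T$. Cauchy–Schwarz now gives
$$\langle|\nabla M_1|\rangle\lesssim T^{-3/4},\qquad\langle|\nabla M_z|\rangle\lesssim T^{-1/2}.$$
The first bound is better because $\chi'=0$. By (2.7),
$$\big\langle|M_1-\langle M_1\rangle|\big\rangle\lesssim T^{-1/4}.\tag{6.4}$$

Let $\mathcal G_0$ be the set of $y$ with $|y|\le T$ and $\int_{I^+}P\le T^{-1/2}$. Its complement has probability $\lesssim T^{-1/2}$. By (5.3), Lemma 7(3) applies for $y\in\mathcal G_0$ with $\varepsilon=T^{-1/2}$. If $N(y)$ is the number of zeros in $I$, then
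$$|M_1(y)-\sigma N(y)|\lesssim T^{-1/2}\qquad(y\in\mathcal G_0).\tag{6.5}$$
By (6.1), $\langle M_1\rangle\to\sigma Q$. So (6.4) and (6.5) show that $Q$ is a limit of integers, hence an integer. It is positive because $\Phi_1$ is positive and nondecreasing.

Let $\mathcal G=\{y\in\mathcal G_0:N(y)=Q\}$. On $\mathcal G_0\setminus\mathcal G$ we have $|M_1-\langle M_1\rangle|\ge\sigma/2$. By (6.4), this set has probability $\lesssim T^{-1/4}$. Now (6.2) follows from Lemma 7(3), and the first bound in (6.3) follows from (6.5).

Finally, (6.1) and (6.3) give $\sigma Q-\Phi_1(T)\lesssim T^{-1/4}$ for good $T$. Every interval $[T/2,T]$ with $T$ large contains a good time, so by monotonicity this holds for all large $T$. By (2.6) and (5.4), the oscillation of $\Phi_z$ on $[T,2T]$ is $\lesssim T^{-1/8}$. This is summable over dyadic $T$, so $\Phi_z$ is bounded. ∎

This completes the proof of (a).

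Let $\langle\cdot\rangle'$ denote the average conditioned on $\mathcal G$. By (6.1), (6.2) and the boundedness of $\Phi_z$, the layers are balanced:
$$\Big|\Big\langle\sum_{j=1}^Qz_j\Big\rangle'\Big|\le C\qquad\text{for all large good }T.\tag{6.6}$$

## 7. The sharp depth estimate

We compare the layers with an equally spaced configuration. Put $\ell=L/(2\mu)$, and define $a_j$ on $\mathcal G$ by
$$z_j=(2j-Q-1)\ell+a_j\qquad(1\le j\le Q).$$
Then $\sum a_j=\sum z_j$. The midpoints of the equally spaced configuration are $s_j=s_j(T)=(2j-Q)\ell$, for $1\le j<Q$.

**Step 1: the interaction is bounded.** Let $\chi(z)=\mu^{-2}(e^{-\mu|z|}+\mu|z|)$. Then $\chi\in C^2$, $\chi>0$, $|\chi'|\le1/\mu$ and $\chi''=e^{-\mu|z|}$. Define
$$F(T)=\sum_{j<Q}\Phi_{\chi(\cdot-s_j(T))}(T),\qquad J(T)=T\sum_{j<Q}\int_{\{t=-T\}}e^{-\mu|z-s_j|}P\rho\,dx .$$
By (5.4), $0\le F\le CL$. Since $|s_j'(T)|\le C/T$, (2.1) and (2.4) give $TF'(T)\ge J(T)-C$. Hence, for large $T_1$,
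$$\int_{T_1}^{T_1^2}J(T)\frac{dT}T\le C\log T_1 .$$
Good times fill at least half of $[T_1,T_1^2]$ in logarithmic measure. So there is a sequence of good times $T\to\infty$ with $J(T)\le C$. We work along this sequence for the rest of the section.

Define the increasing bi-Lipschitz bijections $\theta_\pm(a)=a\pm\frac12|a|$ of $\mathbb R$, and put
$$Y_j=\theta_-(a_j)-\theta_+(a_{j+1}).\tag{7.1}$$
We have
$$e^{-\mu(z_{j+1}-z_j)}=T^{-1}e^{\mu(a_j-a_{j+1})},\qquad\frac{z_j+z_{j+1}}2-s_j=\frac{a_j+a_{j+1}}2 .$$
So Lemma 7(1) gives
$$e^{\mu Y_j}\le CT\int_{I^+}e^{-\mu|z-s_j|}P\,dz\qquad\text{on }\mathcal G.\tag{7.2}$$
In particular $\langle e^{\mu Y_j}\rangle'\le CJ(T)\le C$.

**Step 2: lifting the lowest layer lifts all of them.** Say that a sequence of functions $f=f_T$ on $\mathcal G$ *escapes* if $\langle(K-f)_+\rangle'\to0$ for every $K\in\mathbb R$. We use three elementary facts.

* If $f$ escapes, then $\langle f\rangle'\to+\infty$.
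* If $f$ escapes and $\theta$ is an increasing bi-Lipschitz bijection of $\mathbb R$, then $\theta(f)$ escapes.
* If $f$ escapes and $\langle g_+^2\rangle'\le C$, then $f-g$ escapes. Indeed, for every $K'>0$,
$$(K-f+g)_+\le(K+K'-f)_++g_+^2/K'.$$

Suppose that (c) fails, so that $z+\frac{Q-1}\mu\log\|X\|\to+\infty$ on $Z$. For $y\in\mathcal G$, the point $X=(y,z_1,-T)$ lies in $Z$ and satisfies $\sqrt T\le\|X\|\le|y|+2\sqrt T$. Hence
$$a_1\ge A_T-\frac{Q-1}\mu\log\Big(2+\frac{|y|}{\sqrt T}\Big)$$
for some constants $A_T\to+\infty$. The logarithm has bounded second moment, so $a_1$ escapes.

By (7.1), $a_{j+1}=\theta_+^{-1}(\theta_-(a_j)-Y_j)$. By Step 1, $\langle(Y_j)_+^2\rangle'\le C$. By induction, every $a_j$ escapes. Then $\langle\sum z_j\rangle'\to+\infty$, contradicting (6.6).

This proves the first assertion of (c). If $\Lambda<(Q-1)/\mu$, then (1.3) would contradict it. Hence $Q\le1+\mu\Lambda$.

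## 8. A single layer

Assume $Q=1$.

**Step 1: the interface lies in a slab.** Let $T$ be good and put $\tau=\sqrt T$. Consider the centers $X_0=(y_0,0,-T+\tau)$ with $|y_0|\le T$, and the convex weights $\chi_\pm=(L^2\pm z)_+$.

By (2.3), (5.4) and Proposition 8, $|\Phi_z(X_0,T^9)|\le C$. By (5.3), the region $|z|>L^2$ is negligible at time $-T^9$. So monotonicity and (2.4) give
$$\Phi_{\chi_\pm}(X_0,T)\le\Phi_{\chi_\pm}(X_0,T^9)=L^2\Phi_1(X_0,T^9)\pm\Phi_z(X_0,T^9)+o(1)\le\sigma L^2+C .$$
Put $f_\pm=L^2M_1\pm M_z\ge0$. The left side above is at least $e^{-L^4/4\tau}(G_\tau*f_\pm)(y_0)$. Hence
$$(G_\tau*f_\pm)(y_0)\le\sigma L^2+C\qquad(|y_0|\le T).\tag{8.1}$$

Apply (2.7) at scale $\tau$ around each $y_0$, and integrate against $G_{T-\tau}(y_0)$. Since $G_{T-\tau}*G_\tau=G_T$, (6.3) gives
$$\iint\big|f_\pm(y)-(G_\tau*f_\pm)(y_0)\big|\,G_\tau(y-y_0)\,G_{T-\tau}(y_0)\,dy\,dy_0\le C\sqrt\tau\,\langle|\nabla f_\pm|\rangle\lesssim T^{-1/4}.$$
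The region $|y_0|>T$ is negligible, so (8.1) yields $\langle(f_\pm-\sigma L^2)_+\rangle\le C$.

By (6.3), $L^2\langle|M_1-\sigma|\rangle\to0$. Therefore $\langle|M_z|\rangle\le C$. Since $Q=1$, (6.2) gives $M_{|z|}\le|M_z|+C$ on $\mathcal G$. By (6.1),
$$\Phi_{|z|}(T)\le C\qquad\text{for all large good }T .$$
Now fix any point of $Z$ as center, and let $T\to\infty$ through good times in (2.3) and (2.5). We find that $Z\subset\{|z|<B\}$ for some $B$.

**Step 2: sliding.** This is the argument of [BHM, F1, BH]. For $t\le0$, $u$ has constant sign on each side of the slab. The two signs differ, because the lines over $\mathcal G$ have exactly one zero, which is simple. After reflecting in $z$ if necessary,
$$u<-b\ \text{ for }z\le-B,\qquad u>b\ \text{ for }z\ge B .$$

We use the following comparison principle for ancient solutions $v,w$:

> If $v\le w$ on $\{v>-b\}\cap\{w<b\}$, then $v\le w$ everywhere.

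To prove it, suppose $\sup(v-w)>0$ and translate along a maximizing sequence. At the limiting maximum point, $v>w$ and $W'(v)\le W'(w)$. Since $W'$ is strictly increasing on $[-1,-b]$ and on $[b,1]$, we must have $v>-b$ and $w<b$ there. This contradicts the hypothesis far along the sequence.

Fix $\eta\in\mathbb R^m$ and $\vartheta\le0$. For $s\ge0$ and $t\le 0$, put
$$u^s(y,z,t)=u(y+\eta,z+s,t+\vartheta).$$
The set $\{u>-b\}\cap\{u^s<b\}$ lies in $\{-B<z<B-s\}$. So $u^s\ge u$ for $s\ge2B$. Let $s_*$ be the least $s\ge0$ with $u^s\ge u$, and suppose $s_*>0$.

If $\inf_{|z|\le B}(u^{s_*}-u)>0$, uniform continuity and the comparison principle would allow us to decrease $s_*$. So this infimum is zero. Translating in $y$ and $t$, we obtain a limit solution $U$ such that $U^{s_*}\ge U$, with equality at a point at time $0$.

By the strong maximum principle, $U^{s_*}\equiv U$ for $t\le0$. Iterating this identity gives $U\ge b$ everywhere. This contradicts $U\le-b$ for $z\le-B$.

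Hence $s_*=0$, that is, $u(y+\eta,z,t+\vartheta)\ge u(y,z,t)$. The same argument applied to $-u(y,-z,t)$, with potential $W(-\,\cdot)$, gives the reverse inequality. So $u$ depends only on $z$. It tends to $\pm1$ as $z\to\pm\infty$ by Lemma 5(3), and is therefore a translate of $H$. This proves (d) and completes the proof of Theorem 1. ∎

## 9. Proofs of the corollaries

**Corollary 2.** The hypothesis implies (1.3). Part (c) excludes $Q\ge2$, and part (d) applies. ∎

**Corollary 3.** A nonconstant bounded solution of (1.1) satisfies $|u|<1$. Moreover $|u(x)|\to1$ as $\operatorname{dist}(x,\{u=0\})\to\infty$ [HLSWW, Section 2]. So $\{|u|\le b\}$ lies within a bounded distance of the zero set. Regard $u$ as a time-independent ancient solution. The hypotheses then pass to $Z$, with different additive constants.

Part 1 follows from Corollary 2.

By Modica's monotonicity formula [M], $R^{1-n}\int_{B_R}E$ is nondecreasing, so the limit in part 2 exists in $(0,\infty]$. Integration in polar coordinates shows that it equals $Q$. Part 2 now follows from Theorem 1.

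In part 3 we know that $Q\le2$. Suppose $Q=2$, and use the sequence of times from Section 7, Step 1. Here $s_1=0$ and $m=2$, so
$$J(T)=\frac1{4\pi}\int_{\mathbb R^3}e^{-\mu|z|}P\,e^{-|x|^2/4T}dx .$$
Since $J$ is bounded along the sequence, $e^{-\mu|z|}P\in L^1(\mathbb R^3)$.

Remove the disc $\{|y|\le T^{1/4}\}$ from $\mathcal G$. It has probability $O(T^{-1/2})$, so (6.6) remains valid. By (7.2),
$$\langle e^{\mu Y_1}\rangle'\le C\int_{\{|y|>T^{1/4}\}}e^{-\mu|z|}P\,dx\longrightarrow0 .$$
Since $(K+Y_1)_+\le C_Ke^{\mu Y_1}$, the sequence $-Y_1$ escapes.

The hypothesis gives $a_1\ge-C-\mu^{-1}\log(2+|y|/\sqrt T)$. So $\langle a_1\rangle'\ge-C$, and the negative part of $\theta_-(a_1)$ has bounded second moment. By (7.1), $a_2$ escapes. This contradicts (6.6). Hence $Q=1$, and (d) applies. ∎

**Corollary 4.** The function $u(x,t)=v(x-t\beta)$ is an ancient solution. The point $\tilde x=x-t\beta$ has the same height as $x$, and $|\tilde x|\le C\|X\|^2$ for $\|X\|\ge1$. So
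$$x_n+\mu^{-1}\log\|X\|\ge\tilde x_n+(2\mu)^{-1}\log|\tilde x|-C .$$
Let $\|X\|\to\infty$ in $Z$. Along subsequences with $|\tilde x|\to\infty$, the right side tends to $+\infty$ by hypothesis. Along subsequences with $\tilde x$ bounded, $x_n$ is bounded, so the left side again tends to $+\infty$. Corollary 2 applies. ∎
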